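# Chaotic level lines of quasiperiodic functions occur at one level only

Claude

*Autonomous unpublished manuscript*

**Abstract.** If an almost periodic function on the plane has unbounded level lines at two different levels, then all its level lines lie in parallel strips of bounded width. So, for any number of quasiperiods, chaotic level lines can occur at only one level. We also prove that stable regular behaviour is open and dense in the $C^\infty$ topology for any number of quasiperiods. These results answer two questions of Dynnikov, Maltsev and Novikov. A full-measure conjecture of Dynnikov and Novikov also follows.

## 1. The problems and the results

Let $F:\mathbb T^N\to\mathbb R$ be continuous and let $A:\mathbb R^2\to\mathbb R^N$ be linear and injective. Put
$$f_\omega(p)=F(\omega+Ap),\qquad \omega\in\mathbb T^N .$$
Novikov's problem is to describe the *level lines* of these functions, that is, the connected components of their level sets. A level line is *open* if it is unbounded, and *nonsingular* if it contains no critical point.

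A *track* of direction $u\ne0$ is a path $\gamma:\mathbb R\to\mathbb R^2$, not necessarily simple, whose *deviation* $\sup_t|\gamma(t)-\gamma(0)-tu|$ is finite. A nonsingular open level line is *topologically regular* if it can be parametrized as a track. It then lies in a straight strip and passes through it. Otherwise it is *chaotic*.

### Previous results

- For $N=3$, Zorich [Z] and Dynnikov [D] proved that stable regular behaviour is dense. Dynnikov proved that chaotic lines can occur at only one level.
- For $N=4$, Novikov [N] and Dynnikov–Novikov [DN] proved stable regular behaviour for generic $F$ and an open dense set of planes.
- For general $N$, the levels carrying open lines form a closed interval, possibly a point [DMN, M1]. Maltsev proved that it is a point for quasiperiodic superpositions of two periodic potentials with the same rotational symmetry [M2], and for potentials with dihedral symmetry [M3].

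The introduction of [DMN] states two open problems, neither of which is treated in [DN].

**Problem 1.** Can chaotic level lines occur throughout a nondegenerate interval of levels? This was open already for $N=4$; see also [M1] and the recent account [M4].

**Problem 2.** Is stable regular behaviour dense for $N>4$?

### New results

For a Bohr almost periodic function $f$ on $\mathbb R^2$, define
$$c_-=\inf\{c:\{f<c\}\text{ has an unbounded component}\},$$
$$c_+=\sup\{c:\{f>c\}\text{ has an unbounded component}\}.$$
These numbers are translation invariant and 1-Lipschitz in the uniform norm. They are therefore constant on the *hull* of $f$, the uniform closure of its translates. An open line at level $c$, for any function in the hull, forces $c_-\le c\le c_+$. Open lines at two different levels thus force $c_-<c_+$.

**Theorem 1.** *Let $f$ be almost periodic on $\mathbb R^2$, with $c_-<c_+$.*

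*(a) There are a direction and a number $W$ such that every level line of every function in the hull lies in a strip of that direction and of width $W$.*

*(b) This direction is orthogonal to a nonzero element of the frequency module of $f$. If $f=f_\omega$ and $A\mathbb R^2$ is dense in $\mathbb T^N$, it is $\ker(m\circ A)$ for a primitive integer covector $m$.*

*(c) Suppose $f=f_\omega$ with $F\in C^2$, and the critical points of $f$ at level $c$ are isolated. Then every nonsingular open line at level $c$ is topologically regular.*

Isolated critical points are a standing assumption in [DMN, M1]. So the answer to Problem 1 is no, for every $N$.

**Corollary.** *If the hull of $f$ contains $f\circ R$ for a rotation $R\ne\pm I$, then open lines occur at no more than one level.*

This contains the single-level theorems of [M2, M3]. It needs neither a mirror symmetry nor a bilayer structure.

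Call $(F,A)$ *stable with label $m$* if there are numbers $a<b$ and $W$ with the following property. For every $(F',A')$ close to $(F,A)$, with $F'$ uniformly close to $F$, and for every $\omega$, each strip of width $W$ parallel to the line $\ker(m\circ A')$ contains a track on which $f'_\omega<a$ and a track on which $f'_\omega>b$. This is an open condition. Theorem 1 then applies to all nearby pairs, and the same $m$ gives the direction of their strips.

**Theorem 2.** *For every $N\ge3$, the stable pairs are open and dense among pairs $(F,A)$ with $F\in C^\infty(\mathbb T^N)$.*

This answers Problem 2. By Baire's theorem, a generic $F$ has an open dense set of stable planes, and a generic smooth family of pairs has an open dense set of stable parameters.

Call $(F,A,c)$ *stably integrable* if there is $D$ with the following property. For all nearby $(F',A',c')$, with $F'$ being $C^1$-close to $F$, and for all $\omega$, every nonsingular line of $f'_\omega$ at level $c'$ is either closed of diameter at most $D$ or a track of deviation at most $D$.

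**Theorem 3.** *Let $N\ge3$ and $F\in C^2(\mathbb T^N)$. For almost every $c$, the planes for which $(F,A,c)$ is stably integrable form an open set of full measure.*

For $N=4$ and a generic level this was conjectured in [DN, §4]. For $N>4$ it was not expected there.

**Method.** The key idea comes from [DN]: control all level lines at once by barriers lying below and above the level. We also use their "filled" function and their slicing of a torus into a one-parameter family of smaller tori. In [DN] the barriers come from the three-dimensional theory. The main new step, Proposition 4, produces them from almost periodicity alone. The observation that a small phase shift costs only a small change of level is used in [DMN, M1].

## 2. Three planar lemmas

Tracks with nonparallel directions intersect. A horizontal track separates the points far above it from those far below it. For a horizontal track $P$, write $\operatorname{top}P=\sup_P y$.

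**Lemma 1.** *Horizontal tracks $P,Q$ satisfy $\operatorname{dist}(P,Q)\le|\operatorname{top}P-\operatorname{top}Q|$. Consequently, for all $L,\rho>0$ there is a compact subarc $\sigma\subset P$ with*
$$\operatorname{dist}(\sigma,\sigma+(s,0))<\rho\qquad\text{for all }|s|\le L.\tag{1}$$

*Proof.* Suppose $\operatorname{dist}(P,Q)>r>|\operatorname{top}P-\operatorname{top}Q|$. Choose $p\in P$ of height greater than $\operatorname{top}Q-r$. The upward ray from $p$ misses $Q$. Likewise the upward ray from some $q\in Q$ misses $P$. These rays lie on different vertical lines, say with $p$ on the left.

Go down the first ray and then to the right along $P$. Go down the second ray and then to the left along $Q$. These two paths are disjoint, yet their ends are interlaced on the boundary of a large square. This is impossible.

In particular $\operatorname{dist}(P,P+(s,0))=0$ for every $s$. Compactness of $[-L,L]$ gives (1). ∎

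A *slab* is a set $[x_1,x_2]\times\mathbb R$.

**Lemma 2.** *Let $\Gamma$ be a simple closed curve or a properly embedded line in a horizontal strip of width $W$. Suppose no slab of width $D$ is traversed by two disjoint arcs of $\Gamma$. Then $\Gamma$ is closed with bounded diameter, or is a track with bounded deviation. The bounds depend only on $D$ and $W$.*

*Proof.* A closed $\Gamma$ has horizontal extent at most $D$. For a line, the two ends must go to opposite horizontal infinities. Oriented from left to right, the line never moves back by more than $D$. Parametrize it so that it first reaches $x=l$ at time $l$, for each $l\in\mathbb Z$. ∎

The next proof uses a degree argument of the kind familiar for sums of continua; compare [BJJ].

**Lemma 3.** *Let $C\subset\mathbb R^2$ be open and connected, and let $S=C-C$. Every point of $\operatorname{conv}S$ is a sum of eight elements of $S$.*

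*Proof.* Let $x\in\operatorname{conv}S$. Choose a compact path-connected $K\subset C$, not contained in a line, with $x\in\operatorname{conv}(K-K)$. Choose $u_1,u_2\in K-K$ maximizing $|\det(u_1,u_2)|$. By Cramer's rule, every element of $K-K$, and hence $x$, has coordinates in $[-1,1]$ in this basis.

Take paths $\alpha_i:[0,1]\to K$ with $\alpha_i(1)-\alpha_i(0)=u_i$. The formula
$$(t_1,t_2)\mapsto\sum_i\big(\alpha_i(t_i)-\alpha_i(0)\big)$$
defines a map $\mathbb T^2\to\mathbb R^2/(\mathbb Zu_1+\mathbb Zu_2)$. It is homotopic to the linear isomorphism, so it is onto. Hence $x=s_1+s_2+n_1u_1+n_2u_2$ with $s_i\in K-K$ and $n_i\in\mathbb Z$. Comparing coordinates gives $|n_i|\le3$. Since $0\in S=-S$, the lemma follows. ∎

## 3. Barriers and the proof of Theorem 1

Let $f$ be almost periodic, and put
$$E_\delta=\{v:\|f(\cdot+v)-f\|_\infty<\delta\}.$$
This set is symmetric, relatively dense, and contains a disc about $0$. The translates of $f$ form a totally bounded set. So the plane splits into finitely many *$\delta$-classes* such that two points of one class differ by an element of $E_\delta$.

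For a component $C$ of $\{f<c\}$, let $C^\varepsilon$ be the component of $\{f<c+\varepsilon\}$ containing it. The idea of the next proof is that $C$ behaves like an approximate subgroup, as in Schreiber's theorem [S].

**Proposition 4.** *If $C$ is unbounded, then $C^\varepsilon$ contains a track for every $\varepsilon>0$.*

*Proof.* Put $S=C-C$ and $\delta=\varepsilon/18$. The convex set $\operatorname{conv}S$ is open, symmetric and unbounded, so it contains a line $\mathbb Ru$.

If $v\in S\cap E_\delta$ and $\eta\ge0$, then $C^\eta+v$ is connected, meets $C$, and lies in $\{f<c+\eta+\delta\}$. Thus
$$C^\eta+v\subset C^{\eta+\delta}.\tag{2}$$

Choose a finite set $\Phi\subset C$ representing all $\delta$-classes that meet $C$. Every point of $C$ is a point of $\Phi$ plus an element of $S\cap E_\delta$. By Lemma 3, each $lu$ with $l\in\mathbb Z$ is therefore within $8\operatorname{diam}\Phi$ of a sum of sixteen elements of $S\cap E_\delta$. Add this sum to a fixed point of $C$ and apply (2). We obtain points
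$$p_l\in C^{16\delta},\qquad p_l=lu+O(1).$$

It remains to join $p_l$ to $p_{l+1}$ by paths of bounded diameter. The differences $p_{l+1}-p_l$ are bounded. So the integers split into finitely many groups such that, for $l,l'$ in one group,
$$p_l-p_{l'}\in E_\delta,$$
and $(p_{l+1}-p_l)-(p_{l'+1}-p_{l'})$ lies in a fixed disc about $0$ contained in $E_\delta$.

For one index $l'$ in each group, choose a path from $p_{l'}$ to $p_{l'+1}$ in $C^{16\delta}$. For any other $l$ in the group, translate this path by $p_l-p_{l'}$ and append a short segment ending at $p_{l+1}$. The resulting paths have bounded diameter and lie in $\{f<c+18\delta\}$. Their concatenation is a track in $C^\varepsilon$. ∎

**Lemma 5.** *Suppose there are horizontal tracks $P,Q$ with $\sup_Pf<\inf_Qf$. Then the track in Proposition 4 can be taken horizontal.*

*Proof.* A nonhorizontal track in $C^\varepsilon$ meets $Q$, so $c+\varepsilon>\sup_Pf$. It also meets $P$, so $P\subset C^\varepsilon$. ∎

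Both statements also hold for superlevel sets.

**Proof of Theorem 1(a).** Fix $c_-<a<b<c_+$. Proposition 4 gives tracks $P\subset\{f<a\}$ and $Q\subset\{f>b\}$. They are disjoint, hence parallel. Take them to be horizontal.

Let $\varepsilon=(b-a)/5$. Up to translation, any $g$ in the hull satisfies $\|g-f\|_\infty<\varepsilon$. For every $v\in E_\varepsilon$,
$$g<a+2\varepsilon\ \text{ on }P+v,\qquad g>b-2\varepsilon\ \text{ on }Q+v.\tag{3}$$
Each level set of $g$ misses at least one of these two families of tracks. The heights of the tracks in each family are relatively dense. This proves (a).

**Proof of (b).** Let $G$ be the hull with its compact group structure, or $\mathbb T^N$ in the second statement. The natural homomorphism $\iota:\mathbb R^2\to G$ has dense image, and $v\in E_\varepsilon$ whenever $\iota(v)$ is close enough to $0$.

By (3) and uniform continuity, $\operatorname{dist}(P+v,Q)>0$ for $v\in E_\varepsilon$. By Lemma 1, no vector of $E_\varepsilon$ has second coordinate $\operatorname{top}Q-\operatorname{top}P$. Hence $\iota(\mathbb R\times\{0\})$ is not dense in $G$, and some nontrivial character of $G$ is trivial on it. This character gives the required frequency.

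**Proof of (c).** Let $\Gamma$ be such a line. By (a) it lies in a horizontal strip. Consider smooth paths from below this strip to above it that avoid the critical points at level $c$ and are transverse to that level. Such paths exist. Choose one, $\kappa$, with the fewest crossings of the level.

A minimal path meets $\Gamma$ at most once. Otherwise, reroute it between its first and last meetings through a thin tubular neighbourhood of an arc of $\Gamma$, crossing $\Gamma$ at most once. This lowers the number of crossings.

If $A(s,0)$ is close to $0$ in the torus, then $\kappa+(s,0)$ has the same number of crossings as $\kappa$, so it is also minimal. Such $s$ are relatively dense. Every sufficiently wide slab therefore contains a minimal path, which every arc of $\Gamma$ traversing the slab must meet. Lemma 2 applies. ∎

**Proof of the Corollary.** Suppose $c_-<c_+$. Then $f\circ R<a$ on the nonhorizontal track $R^{-1}P$. By (3), $f\circ R>a$ on some horizontal track. These tracks intersect, a contradiction. ∎

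## 4. Stability and the proof of Theorem 3

### Transporting a track

Suppose that the closure of $\mathbb RA(1,0)$ in $\mathbb T^N$ is a subtorus $H$ of dimension $N-1$, defined by a primitive covector $m$ with $m\circ A\ne0$. Normalize so that $m(A(x,y))=y$. After a linear change of coordinates close to the identity, any nearby $A'$ satisfies the same equation. Then $A'(1,0)$ is tangent to $H$.

Fix $f=f_{\omega_0}$ and $\varepsilon>0$. Choose a small $\delta>0$, depending on $\varepsilon$ and $(F,A)$. Choose $L$ so that $[0,L]A(1,0)$ is $\delta/2$-dense in $H$.

Now let $\Omega\subset\mathbb R^2$ be compact, let $(F',A')$ be sufficiently close to $(F,A)$, and let $\omega\in\omega_0+H$. There are $x_l\in[lL,(l+1)L]$ with $\omega+A'(x_l,0)$ within $\delta$ of $\omega_0$. Hence
$$f'_\omega(\cdot+(x_l,0))\text{ is }\varepsilon\text{-close to }f\text{ on }\Omega,\qquad l\in\mathbb Z.\tag{4}$$
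This holds in $C^1$ if $F$ is $C^1$ and $F'$ is $C^1$-close to it. The number $L$ does not depend on $\Omega$.

Let $P$ be a horizontal track. Choose $\rho<1$ so that $f$ varies by less than $\varepsilon$ over distance $\rho$. Take a subarc $\sigma\subset P$, as long as we wish, satisfying (1) with $2L$ in place of $L$. Let $\Omega$ contain its $\rho$-neighbourhood.

Consecutive arcs $\sigma+(x_l,0)$ can be joined by segments shorter than $\rho$. Traversing all these arcs and segments in turn gives a horizontal track $P'$, the *transport* of $P$. Its deviation is bounded uniformly in $F',A',\omega$, and its heights are within $1$ of heights of $P$. Every value of $f'_\omega$ on $P'$ is within $2\varepsilon$ of a value of $f$ on $P$.

Say that $(F,A)$ has *barriers of rank $j$* if, in suitable linear coordinates on the plane:

- the closure of $\mathbb RA(1,0)$ in $\mathbb T^N$ has dimension $j$;
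- there are $a<b$, phases $\omega_\pm$, and horizontal tracks $P,Q$ with $f_{\omega_-}\le a$ on $P$ and $f_{\omega_+}\ge b$ on $Q$.

**Proposition 6.** *If $(F,A)$ has barriers of rank $N-1$ and $m\circ A\ne0$, then it is stable with label $m$.*

*Proof.* For any $\omega$, the heights $y$ with $\omega+A'(0,y)\in\omega_-+H$ form a coset of $\mathbb Z$. Transport $P$ at each of these heights, with $\varepsilon=(b-a)/5$. Do the same for $Q$ and $\omega_+$. ∎

### Proof of Theorem 3

For almost every $A$, the forms $m\circ A$ and $m'\circ A$ are linearly independent whenever the integer covectors $m,m'$ are. Fix such an $A$. Its image is dense in the torus, and the closure of each line in it has codimension at most one.

Stable integrability is an open condition and depends on $A$ only through its image. By Fubini's theorem, it suffices to prove it for this $A$ and almost every $c$.

**The case $c>c_+$.** Fix $c''\in(c_+,c)$. For each $\omega$, either $f_\omega(0)\le c''$, or $0$ lies in a bounded component of $\{f_\omega>c''\}$, on whose boundary $f_\omega=c''$. In both cases we get a bound on the level line through $0$, if there is one, for all data near $(F,A,c,\omega)$. Compactness of the torus makes the bound uniform. The case $c<c_-$ is symmetric.

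**The case $c_-<c<c_+$.** By Theorem 1(b), the transport construction applies in the direction of the strips. Fix $f=f_{\omega_0}$. Consider the following version of the filled function of [DN]:
$$\bar f(p)=\inf\{s:p\text{ lies in an unbounded component of }\{f<s\}\}.$$
Discard the critical values of $f$, the countable set $\bar f(\mathbb Q^2)$, and the analogous countable set for superlevel sets. By Sard's theorem this removes a null set of $c$.

An unbounded component of $\{f<c\}$ contains a rational point $p$, and now $\bar f(p)<c$. By Lemma 5, the component contains a horizontal track on which $f$ is bounded away from $c$. The same holds for unbounded components of $\{f>c\}$.

Using almost periods, choose such a track in $\{f<c\}$ below $y=-1$, and one in $\{f>c\}$ above $y=2$. Every level curve separates the plane, so the adjacency graph of the components of $\{f\ne c\}$ is a tree. Let $C_0,\dots,C_M$ be the path in this tree between the components containing our two tracks. Each edge on this path separates two unbounded sets, so it is an open curve. Thus every $C_k$ is unbounded.

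Choose horizontal tracks $P_k\subset C_k$ on which $f$ is bounded away from $c$, with $P_0,P_M$ the two already chosen. Join $P_{k-1}$ to $P_k$ by a path $\kappa_k$ that crosses the level once, transversally.

Transport all the $P_k$ using the same $x_l$. Take $\varepsilon$ small, let $\Omega$ contain the $\kappa_k$, and let the chosen subarcs contain their endpoints. For $c'$ near $c$, the transports $P'_k$ miss $\{f'_\omega=c'\}$. By (4), each *rung* $\kappa_k+(x_l,0)$ meets this level set exactly once.

Let $\Gamma$ be any nonsingular line at level $c'$, for any phase. After a vertical shift, $\omega\in\omega_0+H$ and $\Gamma$ meets $\{0\le y<1\}$. So $\Gamma$ is trapped between $P'_0$ and $P'_M$.

Let $\chi_k(p)$ be the mod 2 intersection number of $P'_k$ with the downward ray from $p$. Each $\chi_k$ is constant on $\Gamma$, with $\chi_0=1$ and $\chi_M=0$. Choose $k$ with $\chi_{k-1}\ne\chi_k$ on $\Gamma$.

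Consider the path that comes from the left along $P'_{k-1}$, follows the rung $\kappa_k+(x_l,0)$, and returns to the left along $P'_k$. Its intersection number with the downward ray equals $\chi_{k-1}+\chi_k$ to the left of a slab of bounded width about $x_l$, and equals $0$ to the right. So every arc of $\Gamma$ traversing that slab passes through the unique point of the rung at level $c'$. Lemma 2 applies, with uniform constants. ∎

## 5. Density: proof of Theorem 2

We use one result on three quasiperiods ([Z, D]; see [DMN, Theorem 2.4 and the subsequent discussion]):

> For a dense set of $F\in C^\infty(\mathbb T^3)$, there is a dense set of planes that contain no nonzero integer vector and have open lines throughout a nondegenerate interval of levels.

The inductive step is the following.

**Proposition 7.** *If a smooth pair has barriers of rank $j$, where $2\le j\le N-2$, then arbitrarily $C^\infty$-close pairs have barriers of rank $j+1$.*

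To deduce Theorem 2, perturb any $A$ so that its image lies in a rational three-dimensional subspace. Apply the quoted result on the corresponding subtorus. Here and below, small perturbations on a subtorus extend to small perturbations on $\mathbb T^N$. The proof of Theorem 1 gives barriers. Their rank is less than $3$ by part (b), and greater than $1$ because the plane contains no nonzero integer vector.

Proposition 7 raises the rank to $N-1$. Horizontal tracks have bounded height, so barriers survive small changes of $F$, of $\omega_\pm$, and of the column $A(0,1)$. We can therefore arrange $m\circ A\ne0$ and apply Proposition 6.

The rest of the paper proves Proposition 7.

### 5.1. Reduction to periodic approximations

Let $e=A(1,0)$, let $H$ be the closure of $\mathbb Re$, and split $\mathbb T^N=H\times\mathbb T^{N-j}$.

Approximate the direction of $A(0,1)$ by that of a line dense in $\mathbb T^N$. Approximate this direction in turn by that of an integer vector $w$ whose component in $\mathbb Z^{N-j}$ is primitive. This is possible because $N-j\ge2$. Every coset of the circle $\mathbb Rw$ then passes as close as we wish to both $\omega_\pm$.

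After rescaling $y$, take $A(0,1)=w$. Restrict to a subtorus $H\times\mathbb T^2$ with coordinates $(z,y,t)$ in which $A(x,y)=(xe,y,0)$. We now have the following property, which survives small perturbations of $F$.

**(B)** There are $a<b$ such that every function $f_{z,t}(x,y)=F(z+xe,y,t)$ is at most $a$ on some horizontal track and at least $b$ on another.

Choose $e_i\in\frac1i\mathbb Z^j$ with $e_i\to e$, and put
$$A_i(x,y)=(xe_i,\,y,\,x/i).$$
Then $A_i\to A$, and $g_i=F\circ A_i$ is a function on the torus $\Sigma_i=\mathbb R^2/(i\mathbb Z\times\mathbb Z)$.

**Proposition 8.** *After an arbitrarily small smooth perturbation of $F$, there are $a'<b'$ with the following property. For infinitely many $i$, the torus $\Sigma_i$ contains an essential simple closed curve on which $g_i\le a'$, and one on which $g_i\ge b'$.*

*Proof of Proposition 7 from Proposition 8.* The two curves are disjoint, so their lifts have a common nonzero period $v=v_i\in i\mathbb Z\times\mathbb Z$.

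Put $\varepsilon=(b'-a')/11$. Choose $\delta$ so that $F$ varies by less than $\varepsilon$ over distance $3\delta$. Choose $\rho$ with $\|A\|\rho<\delta$, and $L$ so that $[0,L]e$ is $\delta$-dense in $H$.

Let $\omega_i$ be the image under $A_i$ of a point on the lower curve. Pass to a subsequence with $\omega_i\to\omega$. The component of $\{f_\omega<a'+\varepsilon\}$ containing $0$ is unbounded. Otherwise $F(\omega_i+A_i\,\cdot)>a'$ on its compact boundary for large $i$, and the lifted curve could not leave it.

By Lemmas 5 and 1, there is a compact path-connected set $\sigma\ni0$ that satisfies (1) and lies in $\{f_\omega<a'+2\varepsilon\}$. Fix a large $i$, and add to $\sigma$ the lifted arc from $0$ to $v$. Then
$$F(\omega_i+A_i\,\cdot)<a'+3\varepsilon\ \text{ on }\sigma,\qquad L\,|A_i(1,0)-A(1,0)|<\delta .$$

Choose a tiny vector $\zeta$ tangent to $H$ whose integer multiples are dense in $H$. Choose $A'$ with $A'v=A_iv+\zeta$, so close to $A_i$ that both inequalities persist. The closure of $\mathbb RA'v$ contains $H$ and projects onto a circle in $\mathbb T^2$. So it has dimension $j+1$.

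For $l\in\mathbb Z$, choose $s_l\in[0,L]$ with $l\zeta+s_le$ within $\delta$ of $0$ in $H$. Put $u_l=lv+(s_l,0)$. Both $A'u_l$ and $A'(u_l+v)$ are within $3\delta$ of $0$ in the torus. Hence $F(\omega_i+A'\,\cdot)<a'+4\varepsilon$ on $\sigma+u_l$ and on $\sigma+u_l+v$.

These two sets intersect, because $0,v\in\sigma$. By (1), the second is within $\rho$ of $\sigma+u_{l+1}$. Chaining them gives a track of direction $v$ on which the function is below $a'+5\varepsilon$.

The same construction for the upper curve, with the same $i$ and $A'$, gives a track of direction $v$ above $b'-5\varepsilon$. These are barriers of rank $j+1$. ∎

### 5.2. General position

Fix $(t,c)$. A *leaf* is an immersed cylinder $\{(z+xe,y,t):x\in\mathbb R,\ y\in\mathbb T\}$. The immersion is injective because $j\ge2$. A *singular point* is a point of a leaf where $f_{z,t}=c$ and $\nabla f_{z,t}=0$.

At a singular point the covector $d_zF$ annihilates $e$, so it lies in a fixed space of dimension $j-1$. A *dependent set* is a set of at most $j+1$ singular points on one leaf at which these covectors are linearly dependent.

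**Lemma 9.** *$F$ can be approximated by trigonometric polynomials with the following properties for every $(t,c)$.*

- **(G1)** *A leaf containing a dependent set $I$ has at most $|I|+1$ singular points, and the Hessian matrix of $f_{z,t}$ is nonzero at each of them.*
- **(G2)** *No leaf contains two disjoint dependent sets.*
- **(G3)** *At most two leaves contain dependent sets. If two do, then the full differentials $dF$ are linearly independent on each dependent set.*

*Proof.* Use trigonometric polynomials of degree so large that their 2-jets at any $3j+3$ distinct points can be prescribed. A violation is a system of equations in the unknowns $t,c$, some distinct points, and the projective coefficients $\lambda$ of the linear relations. For fixed unknowns, the equations are independent affine conditions on $F$. The counts are:

| Requirement | New unknowns | Equations | Difference |
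|---|---|---|---|
| Dependent set of size $s$ on a new leaf | $3s+j-2$ | $3s+j-1$ | $-1$ |
| Further disjoint dependent set on that leaf | $3s-1$ | $3s+j-1$ | $-j$ |
| Further singular point on that leaf | $2$ | $3$ | $-1$ |
| Zero Hessian | $0$ | $3$ | $-3$ |
| $\sum\lambda_p\,\partial_tF(p)=0$ | $0$ | $1$ | $-1$ |

Each violation has total difference at most $-3$, while $t,c$ supply only two more unknowns. So the bad polynomials lie in a finite union of smooth images of manifolds of smaller dimension, which is a null set. ∎

Fix such an $F$. Any $j$ singular points on one leaf are dependent, so by (G1) each leaf has at most $j+1$ singular points. By analyticity, its level set is a locally finite graph, and the sign of $f_{z,t}-c$ changes across each edge. A vertex with nonzero Hessian has degree at most four.

### 5.3. The structure of one slice

Fix $(t_0,c)$ and write $f_z=f_{z,t_0}$. Call a point *high* if $f_z>c$ there and *low* if $f_z<c$. Call $z$ *regular* if $c$ is a regular value of $f_z$.

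Almost every $z$ is regular. Indeed, by (G3) at most two leaves contain a singular point with $d_zF=0$. For the other singular points, apply Sard's theorem to the projection $(z,x,y)\mapsto z$ on the smooth part of $\{f_z(x,y)=c\}$.

A *cut* is a smooth essential simple closed curve on the cylinder on which the restriction of $f_z$ has $c$ as a regular value. Among all $z$ and all cuts, choose $z_0$ and $\kappa$ with the least number $n$ of crossings of the level. Assume in this subsection that $n>0$.

Let $V$ be a small open ball about $z_0$. For $z\in V$, the curve $\kappa$ is still a cut with $n$ crossings. More generally, $\kappa+(X,0)$ is a minimal cut for $f_z$ whenever its *phase* $z+Xe$ lies in $V$.

Lift to the plane, and number the crossings on each such cut as $p_k$, $k\in\mathbb Z$, continuously in the phase. The open arc between $p_k$ and $p_{k+1}$ is *gate $k$*. Mark a point in each gate of $\kappa$, periodically and independently of the phase. A *box* is the closed region of the plane between two disjoint lifted cuts of this form.

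**Lemma 10.** *For small $V$:*

*(i) In each box, the two points $p_k$ lie in one component of the level set in the box. These components are compact and project injectively to the cylinder.*

*(ii) For regular $z$, gates with different indices cannot be joined by a path missing the level set.*

*Proof.* By (B) and symmetry, we may assume $c<b$. Take a horizontal track $Q$ on which $f_{z_0}\ge b$. Shrink $V$ so that a fixed $\rho$-neighbourhood of $Q$ is high for all $z\in V$. The vertical integer translates of $Q$ bound the height of level components uniformly. This gives compactness. It also gives injectivity, since a component meeting a vertical translate of itself would have unbounded height.

Let $z$ be regular. A level curve on the cylinder meets a minimal cut at most once. Otherwise, an arc of it between consecutive meetings forms an essential simple closed curve with one of the two arcs of the cut. Pushing this curve off the level arc gives a cut with fewer crossings.

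So a level curve that meets a minimal cut runs from one end of the cylinder to the other, and meets every minimal cut exactly once. In the plane, these curves join $p_k$ on $\kappa+(X,0)$ to $p_{k+s}$ on $\kappa+(X',0)$, for some fixed $s$.

The tracks $Q+(X,0)$ and $Q+(X',0)$ meet these respective cuts in gates with the same index. By Lemma 1 the tracks come within $\rho$ of each other, so those gates are joined by a high path. Hence $s=0$.

This proves (ii), and (i) for regular $z$. Taking Hausdorff limits of the connecting arcs gives (i) for all $z$. ∎

A *link* is a path in a box that joins gates with different indices and is entirely low, or entirely high, except at a finite set $I$ of singular points.

*The image of $I$ in the leaf is a dependent set.* Otherwise there is a vector tangent to $H$ on which all the covectors $d_zF(p)$, $p\in I$, have a prescribed common sign. A small shift of $z$ in that direction makes the whole link strictly low or strictly high. A further small shift to a regular $z$ contradicts Lemma 10(ii).

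Gate $k$ is *pinched* in a box if $p_k$ and $p_{k+1}$ lie in the same level component in that box.

**Lemma 11.** *Modulo $n$, at most two gates are ever pinched, and different ones are pinched on different leaves. At least one gate is never pinched.*

*Proof.* Consider a level component $\Gamma$ in a box that meets the cuts. By planarity and Lemma 10, it contains the points $p_k$ for $r$ consecutive indices, say $1,\dots,r$, on both cuts.

It divides the box into $2r$ outer faces and some inner faces. In cyclic order, the outer faces adjoin gates with indices
$$0,1,\dots,r,r-1,\dots,1.$$
Each face has a connected collar along $\Gamma$ that is entirely low or entirely high. Colour the face accordingly.

Each edge borders one face of each colour, and $\Gamma$ is connected. So any two faces of one colour are joined by a chain of faces of that colour, consecutive ones sharing a vertex. A chain between outer faces with different indices gives a link running through the collars.

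If $r\ge2$, such a link exists, so (G1) applies and every vertex has degree at most four. Let $\mu$ be the number of vertices of degree four. Euler's formula gives $\mu-r+1$ inner faces.

Suppose $r\ge3$. Then links of both colours exist. Take a shortest chain of each colour. If it uses the vertex set $I$, it passes through $|I|-1$ distinct inner faces. By (G1), $|I|\ge\mu-1$. Therefore
$$2(\mu-2)\le\mu-r+1,\qquad \mu-r+1\ge0.$$
These inequalities force $r=3$ and $\mu=2$, so $\Gamma$ is a tree.

Each of its two branch vertices then adjoins four consecutive faces in the cyclic sequence $0,1,2,3,2,1$. Among any four consecutive terms, two opposite ones differ. So each vertex alone supports a link and is a dependent set. This contradicts (G2). Hence $r\le2$.

Two different gates modulo $n$ pinched in one box would therefore come from components with disjoint projections. Their links would give two disjoint dependent sets, again contradicting (G2). Any two boxes on one leaf lie well inside a larger box, in which their pinched gates remain pinched by Lemma 10(i). So each leaf pinches at most one gate, and (G3) gives the bound of two.

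Finally, for some $k$, the points $p_k$ and $p_{k+1}$ of $\kappa$ lie in different components of $\mathbb R^2\setminus Q$. By continuity this holds for all phases in $V$. That gate is never pinched. ∎

We record two consequences of the collar description.

- If gate $k$ is not pinched in a box, its two marked points are joined in the box by a simple arc missing the level set. Call this arc a *rail*. Rails for different gates are disjoint, by Lemma 10(i).
- If gate $k$ is pinched in a box, there is a link joining gates $k-1$ and $k+1$ and missing the rails. Both its endpoints can be placed on whichever of the two cuts we choose, without changing its set $I$.

### 5.4. A local change cannot reverse percolation

For an open set $O\subset\Sigma_i$, let $\operatorname{rk}O$ be the rank of the image of $H_1(O)\to H_1(\Sigma_i)$. We regard functions of $t$ as functions on $\Sigma_i$ through $t=x/i$.

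**Lemma 12.** *For every $(t_0,c)$ there are an open interval $J\ni t_0$ and $\varepsilon>0$ with the following property. Let $h\le h'$ be smooth functions of $t$, bounded in absolute value by $\varepsilon$ and equal outside $J$. If $i$ is large, depending on $h,h'$ only through a bound for their derivatives, it is impossible that*
$$\operatorname{rk}\{g_i+h>c\}=0\quad\text{and}\quad\operatorname{rk}\{g_i+h'>c\}=2.$$

*Proof.* We use two facts about large $i$.

First, if $X/i$ is near $t_0$, then $(g_i+h)(X+x,y)$ is $C^1$-close to $f_{Xe_i}(x,y)$ on bounded ranges of $x$. Second, the phase $Xe_i$ visits any given nonempty open subset of $H$ with gaps bounded independently of $i$.

If $n=0$, a copy of $\kappa$ in $\Sigma_i$ is an essential curve that is low for both functions or high for both. Either alternative gives the claim. So assume $n>0$.

*Constructing an annulus.* If two gates are ever pinched, fix a box in which one of them is pinched, and call it the *special box*. Choose a compact set $V_0\subset V$ with nonempty interior. If there is a special box, let this interior contain its two end phases.

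Let $\ell$ exceed the horizontal extent of $\kappa$, and let $L$ bound the gaps between visits to $V_0$. Boxes with end phases in $V_0$ and lengths in $[\ell,2\ell+L]$ form a compact family. Each has rails for all gates that are never pinched, and rails persist under small perturbations.

Any longer region between two cuts with phases in $V_0$ can be subdivided into pieces of these lengths. Concatenating rails gives $\delta>0$ with the following property for large $i$. Every annulus in $\Sigma_i\cap\{|t-t_0|<\delta\}$ of length at least $\ell$, bounded by two such cuts, is crossed by disjoint rails for all never-pinched gates. These rails miss the level for every perturbation bounded by $\delta$.

If at most one gate is ever pinched, take such an annulus with ends near $t_0\pm\delta/2$.

If two are, let $I$ be the singular set of the link in the special box. By (G3), the full differentials on $I$ are independent. So there is an arbitrarily small shift of $(z,t_0)$, with nonzero $t$-component $\tau$, that makes the link strictly low or strictly high and preserves the rails. Fix one with $|\tau|<\delta/2$.

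For large $i$, this shifted box is reproduced as accurately as we wish in $\Sigma_i$, near time $t_0+\tau$. Use it as one end box of the annulus, with the link ending on the outer cut. Put the other end of the annulus near $t_0-\tau$.

In both cases, choose $J$ well inside the time range of the annulus. Choose $\varepsilon$ so small that the rails, the link, and the crossing patterns on the end cuts persist for $h$ and $h'$.

*Counting connections.* Cutting the annulus along the rails gives discs. If a disc $\Delta$ contains $u$ of the pinched gates, its boundary has $2u+2$ sign changes, hence $u+1$ high arcs. These arcs are the same for $h$ and $h'$.

Let $\pi_\Delta(h)\in\{1,\dots,u+1\}$ be the number of classes of high arcs under connection by high paths in $\Delta$. Then
$$\operatorname{rk}\{g_i+h'>c\}-\operatorname{rk}\{g_i+h>c\}\le\sum_\Delta\big(\pi_\Delta(h)-\pi_\Delta(h')\big).\tag{5}$$
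To see this, attach to $\{g_i+h>c\}$ one abstract arc, mapped into $\Delta$, for each merger of two classes. The discs are simply connected, so every loop in $\{g_i+h'>c\}$ is homotopic in $\Sigma_i$ to a loop from the enlarged space. Each attached arc raises the rank by at most one.

The right side of (5) is at most the number of pinched gates. If that number is two, the link improves the bound by one. Indeed, a high link joins two high arcs of its disc, so $\pi_\Delta(h)\le u$. A low link separates high arcs, so $\pi_\Delta(h')\ge2$. Thus the right side of (5) is always at most one. ∎

### 5.5. Proof of Proposition 8

Let $s$ be a regular value of a smooth function $g$ on a two-torus. If some curve at level $s$ is essential, then both $\{g>s\}$ and $\{g<s\}$ have rank one. Otherwise one of them has rank two and the other has rank zero. Rank zero means that all lifted components are bounded.

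Pass to a subsequence along which $c_-(g_i)$ and $c_+(g_i)$ converge, and put $c=\lim c_-(g_i)$. If $\lim c_+(g_i)>c$, then level curves at regular values between the two limits give the required curves.

Otherwise, cover the $t$-circle by intervals $J_1,\dots,J_M$ from Lemma 12 for this $c$. Take a subordinate smooth partition of unity $\phi_1,\dots,\phi_M$. For an arbitrarily small $\varepsilon>0$, put
$$h_0=0,\qquad h_\nu=\varepsilon(\phi_1+\dots+\phi_\nu).$$
Thus $h_M=\varepsilon$.

For large $i$ and almost every $s\in[\varepsilon/3,2\varepsilon/3]$, the number $c+s$ is a regular value of every $g_i+h_\nu$. The ranks
$$\operatorname{rk}\{g_i+h_\nu>c+s\},\qquad \nu=0,\dots,M,$$
increase from $0$ to $2$. By Lemma 12, applied to $h_{\nu-1}-s$ and $h_\nu-s$, they cannot skip $1$. So some $g_i+h_\nu$ has an essential curve at level $c+s$.

Hence, for each large $i$, one value of $\nu$ works for a set of $s$ of measure at least $\varepsilon/(3M)$. That function has essential curves at two levels at least $\varepsilon/(4M)$ apart. Pass to a subsequence on which $\nu$ is constant and these two levels converge. Then $F+h_\nu(t)$ satisfies Proposition 8.

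This completes the proofs of Proposition 7 and Theorem 2. ∎

## References

[BJJ] T. Banakh, E. Jabłońska, W. Jabłoński, *The continuity of additive and convex functions, which are upper bounded on non-flat continua in $\mathbb R^n$*, arXiv:1805.01997.

[D] I. A. Dynnikov, *The geometry of stability regions in Novikov's problem on the semiclassical motion of an electron*, Russian Math. Surveys 54:1 (1999).

[DMN] I. A. Dynnikov, A. Ya. Maltsev, S. P. Novikov, *Geometry of quasiperiodic functions on the plane*, Russian Math. Surveys 77:6 (2022), 1061–1085; arXiv:2306.11257.

[DN] I. A. Dynnikov, S. P. Novikov, *Topology of quasiperiodic functions on the plane*, Russian Math. Surveys 60:1 (2005); arXiv:math/0410464.

[M1] A. Ya. Maltsev, *On the Novikov problem with a large number of quasiperiods and its generalizations*, Proc. Steklov Inst. Math. 325 (2024); arXiv:2309.01475.

[M2] A. Ya. Maltsev, *On the Novikov problem for superposition of periodic potentials*, Regul. Chaotic Dyn. 31:4 (2026), 632–667; arXiv:2409.09759.

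[M3] A. Ya. Maltsev, *On the Novikov problem for dihedral symmetry potentials*, arXiv:2505.07657.

[M4] A. Ya. Maltsev, *On the types of quasiperiodic potentials and level surfaces of quasiperiodic functions*, arXiv:2610.34989.

[N] S. P. Novikov, *Levels of quasiperiodic functions on a plane, and Hamiltonian systems*, Russian Math. Surveys 54:5 (1999).

[S] J.-P. Schreiber, *Approximations diophantiennes et problèmes additifs dans les groupes abéliens localement compacts*, Bull. Soc. Math. France 101 (1973).

[Z] A. V. Zorich, *A problem of Novikov on the semiclassical motion of an electron in a uniform almost rational magnetic field*, Russian Math. Surveys 39:5 (1984).
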